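# Screening in quiver matrix models and the Airy conjecture for affine ADE theories on the squashed sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_N$ be the partition function on the squashed sphere $S^3_b$ of a quiver gauge theory with gauge group $\prod_rU(d_rN)$, vector-like matter and no Chern–Simons terms. Under three explicit conditions on the quiver we prove, for every $b>0$,
$$Z_N=e^{\mathcal A}\mathcal C^{-1/3}\operatorname{Ai}\big(\mathcal C^{-1/3}(N-\mathcal B)\big)\big(1+O(e^{-c\sqrt N})\big),$$
and we compute $\mathcal B$ and $\mathcal C$. The class contains the flavoured $\mathcal N=4$ quivers on all affine ADE graphs. It includes $\widehat E_6,\widehat E_7,\widehat E_8$, for which we know of no earlier derivation even on the round sphere.

The analytic input is an asymptotic formula for a generating function at parameters of either sign, obtained by opening a lens inside the expectation. It shows that the underlying gas screens every localized background charge up to an exponentially small error. A loop equation then becomes Airy's equation. Chern–Simons terms are not treated, and $\mathcal A$ is not evaluated.

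## 1. Introduction and statement of results

### 1.1 The problem

Fix $b>0$ and put $Q=b+1/b$. For $|\alpha|<Q$ let
$$D_\alpha(x)=\exp\int_0^\infty\Big[\frac{\sinh(\alpha t)\cos(2xt)}{\sinh(bt)\sinh(t/b)}-\frac\alpha t\Big]\frac{dt}t .$$
This is the one-loop factor of two chiral multiplets in conjugate representations, both of R-charge $1-\alpha/Q$.

A *vector-like quiver* is a connected graph on nodes $1,\dots,p$, with loops and multiple edges allowed, together with finitely many flavours attached to nodes. Every loop, edge and flavour carries its own $\alpha\in(-Q,Q)$, and $\alpha>0$ on edges. Given positive integers $d=(d_r)$ and $\lambda\in\mathbb R^p$, localization [5] gives
$$
\begin{aligned}
Z_N=\int&\prod_r\frac1{(d_rN)!}\prod_{i=1}^{d_rN}e^{\pi\lambda_rx_{r,i}}dx_{r,i}\prod_{i<j}4\sinh\big(\pi b(x_{r,i}-x_{r,j})\big)\sinh\big(\pi(x_{r,i}-x_{r,j})/b\big)\\
&\times\prod_{\text{loops}}\prod_{i,j}D_\alpha(x_{r,i}-x_{r,j})^{1/2}\prod_{\text{edges}}\prod_{i,j}D_\alpha(x_{r,i}-x_{t,j})\prod_{\text{flavours}}\prod_iD_\alpha(x_{r,i}).
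\end{aligned}\tag{1.1}
$$
We take (1.1) as the definition of $Z_N$.

**Problem 1.1 (Airy conjecture).** For a quiver describing $N$ M2-branes, are there constants $\mathcal A,\mathcal B$ and $\mathcal C,c>0$ such that
$$Z_N=e^{\mathcal A}\mathcal C^{-1/3}\operatorname{Ai}\big(\mathcal C^{-1/3}(N-\mathcal B)\big)\big(1+O(e^{-c\sqrt N})\big)\ ?\tag{AIRY}$$

The conjecture for general squashing is due to Bobev, Hong and Reys and to Hristov [2, 3]. It is surveyed, for equal ranks, in [4], which asks how generally it holds for non-chiral quivers.

Three groups of cases have been derived in the physics literature:

- circular quivers on the round sphere [6, 7, 8];
- $\widehat D$ quivers on the round sphere [9, 10], see also [11];
- certain theories at special values of $b$, or with a mass tuned to $b$ [12, 13].

Each of these can be rewritten, through Cauchy determinants, as a free Fermi gas. No such rewriting is known for generic squashing and R-charges, where the all-order evidence is numerical or holographic [4, 15]. For the $\widehat E$ quivers we know only of saddle-point computations of the leading $N^{3/2}$ term [14].

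### 1.2 Main results

Put $E=e_re_r^T$ for a loop at $r$, and $E=e_re_t^T+e_te_r^T$ for an edge $\{r,t\}$. Define
$$\mathsf P(q)=\sinh\tfrac{Qq}2\,I-\sum_{\text{loops, edges}}\sinh\tfrac{\alpha q}2\,E,\qquad K=2\mathsf P'(0),\qquad R(q)=\frac{\mathsf P(q)}{2\sinh\frac{bq}2\sinh\frac q{2b}},$$
and $a_\pm=\pi\big(\sum_{\text{flavours}}\alpha e_r\mp\lambda\big)$. We assume:

- **(Q1)** $Kd=0$.
- **(Q2)** $\mathsf P(q)$ is positive definite for $q>0$, and $d\cdot\mathsf P'''(0)d>0$.
- **(Q3)** $\pi\,m\cdot Km+a_\pm\cdot m>0$ for all nonzero $m\in\mathbb Z_{\ge0}^p$.

Condition (Q1) is the usual cancellation of long-range forces, and (Q3) makes (1.1) converge. If every loop has $\alpha\ge0$, then (Q2) follows from (Q1) by Lemma 2.2. Define $A_\pm=d\cdot a_\pm$, and define $v$ and $\mathcal L_2$ by
$$\mathcal L(q):=\frac q{2\pi}R(q)^{-1}=\frac{dd^T}v+q^2\mathcal L_2+O(q^4).\tag{1.2}$$

**Theorem 1.2 (Airy formula; proved in §6).** *Under (Q1)–(Q3), for every $b>0$, (AIRY) holds with a real constant $\mathcal A$ and*
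$$\mathcal C=\frac1{2v}\sum_\pm\frac1{A_\pm},\qquad \mathcal B=\sum_\pm\frac1{A_\pm}\Big(\frac{a_\pm\cdot\mathcal L_2a_\pm}2-\frac1{2\pi}\int_0^\infty\log\det R\,dq\Big)-\frac Jv,\tag{1.3}$$
*where $J=\frac\pi{12}\sum_{\rm flavours}d_r\,\alpha\,(Q^2-2-\alpha^2)$.*

The quiver and $b$ are fixed first. The number $c$ and the implied constant depend on them.

Now let $\Gamma\subset SU(2)$ be a nontrivial finite group. Take its McKay graph, with $p$ nodes and affine Cartan matrix $\mathsf C$, and let $d_r$ be the dimensions of the irreducible representations. Fix $0<\alpha<Q$ and put $g=Q-\alpha$. Give each edge the parameter $\alpha$. At node $r$ attach one loop with parameter $Q-2\alpha$ and $f_r\ge0$ flavours with parameter $\alpha$. Let $k=d\cdot f\ge1$ and $\lambda=\tau\alpha f$, where $|\tau|<1$. The superconformal point is $\alpha=Q/2$, $\tau=0$.

**Corollary 1.3 (affine ADE quivers; proved in §7).** *For these theories (AIRY) holds with*
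$$\mathcal C=\frac2{\pi^2\alpha^2g^2k|\Gamma|(1-\tau^2)},$$
$$\mathcal B=\frac1{1-\tau^2}\Big[\frac pk\,\frac{1-Q\alpha}{6\alpha^2}+\frac2{3\alpha gk|\Gamma|}\Big]+\frac k{|\Gamma|}\Big[\frac1{24}+\frac{1-Qg}{6g^2}\Big]+\frac{f\cdot\mathsf C^+f}{2k},$$
*where $\mathsf C^+$ is the pseudo-inverse of $\mathsf C$.*

**Corollary 1.4 (grand potential; proved in §7).** *Under (Q1)–(Q3), as $\mu\to+\infty$,*
$$\log\sum_{N\ge0}e^{\mu N}Z_N=\tfrac13\mathcal C\mu^3+\mathcal B\mu+\mathcal A+O(e^{-c\mu}).$$

### 1.3 Supporting result and method

The integrand of (1.1) is positive, so it defines a gas with $p$ species. Write $\xi(f)=\sum_{r,i}f_r(x_{r,i})$. The potential $U$ and the class $\mathcal H$ of analytic test functions are defined in §2.

**Theorem 1.5 (signed generating function; proved in §6).** *Let $f\in\mathcal H$ and $\ell(f)=v^{-1}\int d\cdot f$. Uniformly for bounded real $t$,*
$$\log\mathbb E\,e^{t\xi(f)}=-t\!\int\! U\cdot\mathcal Lf+\frac{t^2}2\!\int\! f\cdot\mathcal Lf+\log\frac{\operatorname{Ai}(\mathcal C^{-1/3}(N-t\ell(f)-\mathcal B))}{\operatorname{Ai}(\mathcal C^{-1/3}(N-\mathcal B))}+O(e^{-c\sqrt N}).$$

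The proof has parallels with Azimifard's treatment of the sine process [1]. There the generating function of the particle number is evaluated for both signs of its parameter. Its logarithmic derivative is controlled by opening a lens, the resulting differential relation is integrated from infinity, and differences in the parameter recover the counts. Our argument has analogous steps, although no theorem of [1] is invoked.

Our gas is not determinantal, so there is no Riemann–Hilbert problem to deform. A random meromorphic function takes the place of the lens jump. The main further difficulty is that, for $p>1$, the particles interact through a linearly growing potential.

**Remark 1.6 (debts).** Loop equations go back, in rigorous form, to [17], and are developed for general pair interactions in [18]. Integrating a product over the particles along a contour recalls the Nekrasov equations of [19]. Our function is the "anti-eigenvalue" insertion of [20]. The electric-field form of the one-dimensional Coulomb energy is classical [21]. The leading-order picture, with density and support both of size $\sqrt N$, is that of [22].

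### 1.4 Organization of the paper

Section 2 passes to a general gas. Section 3 introduces background charges. Section 4 proves a local law, which makes the lens term small. Section 5 proves screening, and Section 6 derives Airy's equation. The corollaries are proved in Section 7.

## 2. Setting and dictionary

### 2.1 Conventions

We use $\hat f(q)=\int f(x)e^{-iqx}dx$. Let $\mathcal H$ consist of the scalar, vector or matrix functions that, for some $\eta>0$, are holomorphic in $|\operatorname{Im}z|<\eta$ and satisfy $|f(z)|\le\eta^{-1}e^{-\eta|\operatorname{Re}z|}$ there. A subset is *bounded* if one $\eta$ serves for all its members. The Fourier transform preserves bounded sets. Potentials, backgrounds and test functions are real on $\mathbb R$.

For $0\le\varepsilon\le\frac12$ put
$$\phi_\varepsilon(x)=\log\frac{\cosh^2\pi x}{\sinh^2\pi x+\sin^2\pi\varepsilon},\qquad \hat\phi_\varepsilon(q)=\frac{2\pi}q\,\frac{\cosh((\frac12-\varepsilon)q)-1}{\sinh(q/2)}.\tag{2.1}$$
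Then $0=\phi_{1/2}\le\phi_\varepsilon\le\phi_0=-\log\tanh^2\pi x$. The constants $C,c>0$ never depend on the number of particles, on $\varepsilon$, or on the point $x_0$ introduced in §3.

### 2.2 The gas

Let $V$ be a $p\times p$ matrix function and $U$ a vector function. We assume:

- **(H1)** $V=\phi_0I-K\log(2\cosh\pi x)+W$, where $W\in\mathcal H$ is even and symmetric. The matrix $K$ is symmetric and irreducible, has nonpositive off-diagonal entries, and satisfies $Kd=0$.
- **(H2)** $\hat V(q)$ is positive definite for real $q\ne0$, and $v:=\int d\cdot Vd>0$.
- **(H3)** $U''\in\mathcal H$ and $U'\to\pm a_\pm$ at $\pm\infty$, with $a_\pm$ satisfying (Q3). With $U_0(x)=a_\pm|x|$ for $\pm x>0$, we have $d\cdot(U-U_0)\to0$ at $\pm\infty$.

Define $\varkappa_r>0$ by $e^{-V_{rr}(x)}\sim(2\pi\varkappa_rx)^2$ as $x\to0$. Particle $i$ has species $r_i$, and $\xi$ is the vector of counting measures. For a vector $\mathbf N$ of particle numbers put
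$$Z_{\mathbf N}[w]=\prod_r\frac{\varkappa_r^{N_r}}{N_r!}\int\exp\Big(\xi(w)-\sum_{i<j}V_{r_ir_j}(x_i-x_j)\Big)dx .$$
We write $V(\sigma,\sigma')=\int\sigma\cdot(V*\sigma')$, and similarly for other kernels.

We record three consequences of the hypotheses.

First, $u\cdot Ku=\frac12\sum_{r\neq t}|K_{rt}|d_rd_t(u_r/d_r-u_t/d_t)^2$, so $K\ge0$ with kernel $\mathbb Rd$. Its proper principal submatrices are positive definite with nonpositive off-diagonal entries, and hence have entrywise nonnegative inverses. Splitting $m$ along $\mathbb Rd\oplus d^\perp$, and using (Q3) for the finitely many small $m$, we get
$$\pi\,m\cdot Km+a_\pm\cdot m\ge c|m|_1\qquad(m\in\mathbb Z^p_{\ge0}).\tag{2.2}$$

Second, write $V=V_C+S$ with $V_C=-\pi K|x|$. Then $S-\phi_0I$ is continuous and decays exponentially, and
$$\hat V=2\pi K/q^2+\hat S=:2\pi R/q .$$
In a thin strip, $R=I+O(e^{-c\operatorname{Re}q})$ as $\operatorname{Re}q\to+\infty$. Inverting in blocks along $\mathbb Rd\oplus d^\perp$ shows that $\mathcal L=\hat V^{-1}$ is holomorphic at $0$, with expansion (1.2). So $\mathcal L$ is holomorphic and $O(1+|q|)$ in a thin strip. On $\mathbb R$,
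$$\hat V\ge c(1+|q|)^{-1},\qquad \|\hat S\|\le C(1+|q|)^{-1}.\tag{2.3}$$

Third, put $\mathcal L_0=dd^T/v$ and $\mathcal N(q)=(\mathcal L(q)-\mathcal L_0)/q^2$. When $f''\in\mathcal H$, the multiplier $\mathcal L$ acts by $\mathcal Lf=\mathcal L_0f-\mathcal Nf''$.

**Theorem 2.1 (proved in §6).** *Under (H1)–(H3), $Z_N:=Z_{Nd}[-U]$ satisfies (AIRY) and (1.3), with $J=\int d\cdot(U-U_0)$.*

### 2.3 The dictionary

**Lemma 2.2.** *Under (Q1)–(Q3), the integral (1.1) equals $Z_{Nd}[-U]$ for a gas satisfying (H1)–(H3), with the same $K,R,a_\pm,J$. If all loops have $\alpha\ge0$, then (Q1) implies (Q2).*

*Proof.* Take
$$V=-\log\big(4\sinh(\pi bx)\sinh(\pi x/b)\big)I-\sum\log D_\alpha\,E,\qquad U=-\sum_{\rm flavours}\log D_\alpha\,e_r-\pi\lambda x .$$
The Fourier transform of $\log D_\alpha+\pi\alpha|x|$ is
$$\frac\pi q\,\frac{\sinh(\alpha q/2)}{\sinh(bq/2)\sinh(q/2b)}-\frac{2\pi\alpha}{q^2}.$$
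Its value at $0$ is $-\frac{\pi\alpha}{12}(Q^2-2-\alpha^2)$, which gives $J$. Comparison with the case $b=\alpha=1$, where $D_1=1/(2\cosh\pi x)$, shows that $\log D_\alpha+\alpha\log(2\cosh\pi x)\in\mathcal H$.

The transform of $\log(1-e^{-2\pi b|x|})$ is $2\pi b/q^2-\frac\pi q\coth\frac q{2b}$. Adding the contributions gives $\hat V=2\pi R/q$ and $v=\frac{2\pi}3d\cdot\mathsf P'''(0)d$. Moreover $\varkappa_r=\prod_{\text{loops at }r}D_\alpha(0)^{1/2}$, which is exactly the product of the diagonal factors in (1.1) per particle.

For the last claim, $\sinh(\alpha t)/\alpha$ increases strictly with $\alpha\geq0$. So $Kd=0$ gives $\mathsf P(q)d>0$ and $\mathsf P'''(0)d>0$ entrywise. A symmetric matrix with nonpositive off-diagonal entries that maps a positive vector to a positive vector is positive definite. ∎

## 3. Background charges

Call $\sigma\in\mathcal H$ *neutralizing for $\mathbf N$* if $\mathbf N-\int\sigma=\nu d$ for some real $\nu$. For such $\sigma$ put
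$$\mathcal Z_{\mathbf N}(\sigma)=Z_{\mathbf N}[V*\sigma-U]\,\exp\big(\sigma(U)-\tfrac12V(\sigma,\sigma)\big).$$
Our aim is to show that this depends only on $\nu$, up to an exponentially small error.

### 3.1 Smeared point charges

Fix a species $s$. For $0<\varepsilon\le\frac12$ put
$$g_\varepsilon=\phi_\varepsilon-\phi_0+2\pi\varepsilon(1-\varepsilon)e^{-\pi x^2},\qquad \hat\sigma^\varepsilon=e_s+\hat g_\varepsilon\,\mathcal Le_s .$$

**Lemma 3.1.** *We have $\sigma^\varepsilon\in\mathcal H$, $\int\sigma^\varepsilon=e_s$ and $V*\sigma^\varepsilon=Ve_s+g_\varepsilon e_s$. Moreover $\partial_\varepsilon\sigma^\varepsilon=(h^\varepsilon)'$, where the functions $h^\varepsilon_re^{-\delta_{rs}\phi_\varepsilon}$ stay in a bounded subset of $\mathcal H$ for $0<\varepsilon\le\frac12$.*

*Proof.* By (2.1), $\hat g_\varepsilon$ is even and vanishes at $0$. For $\operatorname{Re}q\ge1$ in a thin strip, uniformly in $\varepsilon$,
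$$\hat g_\varepsilon=\tfrac{2\pi}q(e^{-\varepsilon q}-1)+O(e^{-c\operatorname{Re}q}),\qquad \hat\sigma^\varepsilon=e^{-\varepsilon q}e_s+O(e^{-c\operatorname{Re}q}).\tag{3.1}$$
The same holds after differentiating in $\varepsilon$. This gives the first two claims.

The measure $\sigma^\varepsilon-e_s\delta_0$ has zero mass and zero first moment. Its potential therefore decays, and is determined by its Fourier transform. This gives the third claim.

Finally, $\hat h^\varepsilon=\partial_\varepsilon\hat\sigma^\varepsilon/(iq)$ is odd, holomorphic in the strip, and equal to $ie^{-\varepsilon q}e_s+O(e^{-c\operatorname{Re}q})$. Hence $h^\varepsilon-\frac1{2\pi}\phi_\varepsilon'e_s$ is bounded in $\mathcal H$. It remains to note that $e^{-\phi_\varepsilon}=1-\cos^2\pi\varepsilon/\cosh^2\pi x$ and $\phi_\varepsilon'e^{-\phi_\varepsilon}=-(e^{-\phi_\varepsilon})'$. ∎

### 3.2 Energy bounds

**Standing data for §§3–5.** We fix a bounded set $\mathfrak B\subset\mathcal H$ and species $r,s$. We take $\sigma=\sigma^{\rm reg}+\sigma^\varepsilon$ with $\sigma^{\rm reg}\in\mathfrak B$, neutralizing for $\mathbf N$. The number $n=|\mathbf N|_1$ is large. The case $\varepsilon=\frac12$ covers all regular backgrounds. Write
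$$w=V*\sigma-U=\phi_\varepsilon e_s+w^\circ .$$
Choose $\eta\in(0,\frac1{16}]$ so small that $w^\circ$, $W$ and the members of $\mathfrak B$ are holomorphic, with their usual bounds, for $|\operatorname{Im}z|\le2\eta$.

For $z=x_0\pm i\eta$ let $\psi_z(t)=\operatorname{Re}V(z-t)e_r$. The *probed gas* has particle numbers $\mathbf N+e_r$ and potential $w+\psi_z$.

In both the original and the probed gas, the potential has the form
$$\phi_\varepsilon e_s+V_C*\mathfrak b-U_0+O(1),\qquad K(\xi-\mathfrak b)(\mathbb R)=0.\tag{3.2}$$
For the probed gas $\mathfrak b=(\int\sigma)\delta_0+e_r\delta_{x_0}$. For the original gas we omit the second term and set $x_0=0$.

Let $\mathcal E$ be the energy, that is, minus the exponent in the weight. Let $M$ be the largest number of particles in a closed unit interval. Let $x_*$ be the particle of species $s$ nearest to $0$.

**Lemma 3.2.** *For either gas, with partition function $Z$,*
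$$\mathcal E\ge c\sum_i|x_i|-Cn(M+|x_0|)-\phi_\varepsilon(x_*),\qquad \varepsilon Z\le e^{Cn^2+Cn|x_0|}.$$
*If $|x_0|\le\sqrt n$, then also $\varepsilon Z\ge e^{-Cn^{3/2}}$.*

*Proof.* For $t\ne0$, let $m(t)$ and $\tilde m(t)$ be the masses that $\xi$ and $\xi-\mathfrak b$ give to the half-line that starts at $t$ and avoids $0$. By (3.2),
$$\xi(U_0)+\tfrac12V_C(\xi-\mathfrak b,\xi-\mathfrak b)=\int\big(a_\pm\cdot m+\pi\,\tilde m\cdot K\tilde m\big)dt .\tag{3.3}$$
We have $\tilde m=m$ except between $0$ and $x_0$, where $\tilde m=m-e_r$. By (2.2), the right side of (3.3) is at least $c\sum|x_i|-Cn|x_0|$. Also $V_C(\mathfrak b,\mathfrak b)=O(|x_0|)$.

The terms $S-\phi_0I$ contribute at least $-CnM$, and the terms $\phi_0$ are nonnegative. Every other particle $x_j$ of species $s$ has $|x_j-x_*|\le2|x_j|$, so
$$\phi_\varepsilon(x_j)\le\phi_0(x_j-x_*)+2\log2 .$$
This proves the bound on $\mathcal E$. The upper bound on $Z$ follows because $\int e^{\phi_\varepsilon-c|x|}dx\le C/\varepsilon$.

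For the lower bound, put one particle of species $s$ in $[0,\varepsilon]$, where $e^{\phi_\varepsilon}\ge c\varepsilon^{-2}$. Put the others in intervals of length $n^{-1/2}$, separated by gaps of the same length and starting at $1$. Order them so that, with $O(1)$ exceptions, consecutive blocks contain $d_t$ particles of each species $t$. Then $\tilde m$ is bounded modulo $\mathbb Rd$, and each particle has short-range and external energy $O(\sqrt n)$. The volume and factorials cost $e^{-Cn\log n}$. ∎

**Lemma 3.3 (a point charge absorbs a particle).** *If $\sigma^{\rm reg}$ is neutralizing for $\mathbf N$, then*
$$\lim_{\varepsilon\to0}\mathcal Z_{\mathbf N+e_s}(\sigma^{\rm reg}+\sigma^\varepsilon)=\mathcal Z_{\mathbf N}(\sigma^{\rm reg}).$$

*Proof.* Let $u=V*\sigma^{\rm reg}-U$. We must show that
$$Z_{\mathbf N+e_s}[u+V*\sigma^\varepsilon]\,e^{-\sigma^\varepsilon(u)-V(\sigma^\varepsilon,\sigma^\varepsilon)/2}\to Z_{\mathbf N}[u].$$

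First, $\sigma^\varepsilon(u)=u_s(0)+\int g_\varepsilon(\mathcal Lu)_s\to u_s(0)$. Second, by Lemma 3.1,
$$V(\sigma^\varepsilon,\sigma^\varepsilon)=(V*\sigma^\varepsilon)_s(0)+\int g_\varepsilon\sigma^\varepsilon_s .$$
The first term is $-2\log(2\pi\varkappa_s\varepsilon)+o(1)$. By (3.1) and Parseval's identity, the second is
$$2\int_0^\infty(e^{-2\varepsilon q}-e^{-\varepsilon q})\frac{dq}q+o(1)=-2\log2+o(1).$$
So $e^{-V(\sigma^\varepsilon,\sigma^\varepsilon)/2}\sim4\pi\varkappa_s\varepsilon$.

Now single out $x_*$ in the integral. Near $0$ it carries the factor
$$4\pi\varkappa_s^2\varepsilon\, e^{(V*\sigma^\varepsilon)_s(x_*)}\sim\frac{\varepsilon}{\pi(x_*^2+\varepsilon^2)},$$
which converges to $\delta_0$. As $x_*,\varepsilon\to0$, the interaction of any other particle with $x_*$ cancels its interaction with $\sigma^\varepsilon$. The factor $e^{u_s(x_*)}$ cancels $e^{-u_s(0)}$. The energy bound of Lemma 3.2 justifies dominated convergence. ∎

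## 4. The local law and the size of the lens term

For $z=x_0\pm i\eta$ define
$$\mathcal Y_r(z)=e^{-\operatorname{Re}w^\circ_r(z)}\,\frac{Z_{\mathbf N+e_r}[w+\psi_z]}{Z_{\mathbf N}[w]} .$$
By Lemma 3.2, for all $x_0$,
$$\mathcal Y_r(z)\le e^{Cn^2+Cn|x_0|}.\tag{4.1}$$

**Proposition 4.1.** *There is $\delta>0$ such that $\mathcal Y_r(z)\le e^{-c\sqrt n}$ for $|x_0|\le\delta\sqrt n$ and large $n$.*

Throughout this section we work in the probed gas, with $|x_0|\le\sqrt n$.

### 4.1 Good configurations

For a set $\mathcal J$ of particles, let $\mathcal E_{\mathcal J}$ be the part of the energy that involves $\mathcal J$, viewed as a function of their positions.

**Lemma 4.2.** *With probability at least $\frac12$ we have $M\ge c_1\sqrt n$, and*
$$\mathcal E_{\mathcal J}(x_{\mathcal J})\le\operatorname*{avg}_{I^{\mathcal J}}\mathcal E_{\mathcal J}+C\log n+|\mathcal J|\log\frac1{|I|}\tag{4.2}$$
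*for every bounded interval $I$ and every $\mathcal J$ with $|\mathcal J|\le|d|_1$.*

We call such configurations *good*.

*Proof.* By Lemma 3.2, the events $\{\sum|x_i|>n^3\}$ and $\{M\le\sqrt n,\ \sum|x_i|>C'n^{3/2}\}$ have probability $O(e^{-n})$ when $C'$ is large. Off the second event, either $M>\sqrt n$ or half of the particles lie in $|x|\le2C'\sqrt n$. In both cases $M\ge c_1\sqrt n$.

Given the other particles, $x_{\mathcal J}$ has density $e^{-\mathcal E_{\mathcal J}}/\int e^{-\mathcal E_{\mathcal J}}$. The probability that $x_{\mathcal J}\in[-n^3,n^3]^{\mathcal J}$ and that this density is below $n^{-C}$ at $x_{\mathcal J}$ is at most $(2n^3)^{|\mathcal J|}n^{-C}$. Take a union bound over $\mathcal J$. Then bound $\int e^{-\mathcal E_{\mathcal J}}$ from below by Jensen's inequality on $I^{\mathcal J}$. ∎

### 4.2 A Liouville lemma

**Lemma 4.3.** *Let $\zeta$ be a vector of nonnegative measures with uniformly bounded mass on unit intervals. Let $\Psi$ be bounded, with $d\cdot\Psi=0$ and $\Psi''=-2\pi K\zeta$. Put $H=\Psi+S*\zeta$. Suppose there are constants $\gamma_t$ such that $H_t\ge\gamma_t$ Lebesgue-a.e. and $H_t\le\gamma_t$ $\zeta_t$-a.e. Then $\zeta=\theta d\,dx$ for some $\theta\ge0$, and $\Psi$ is constant.*

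*Proof.* Put
$$\theta=\max(d\cdot\gamma,0)/v,\qquad \omega=\zeta-\theta d\,dx,\qquad \beta=\gamma-\theta\hat S(0)d .$$
Then $d\cdot\beta\le0$, and $d\cdot\beta=0$ unless $\theta=0$. Let $\tilde\Psi$ be $\Psi$ minus the projection of $\beta$ on $d^\perp$. Then
$$\tilde\Psi+S*\omega=H-\gamma+\frac{d\cdot\beta}{|d|^2}\,d .$$
The product of the right side with $\omega$ is a nonpositive measure. Let $\chi=\chi_0(\cdot/\Lambda)$, where $\chi_0\in C_c^\infty$ equals $1$ near $0$. We obtain
$$\int\chi^2(\tilde\Psi+S*\omega)\cdot d\omega\le0.\tag{4.3}$$
The integral converges absolutely. Indeed, $H_t\le\gamma_t$ bounds $\phi_0*\zeta_t$ at $\zeta_t$-almost every point.

Put
$$e=-\tfrac1{2\pi}K^+(2\chi'\tilde\Psi'+\chi''\tilde\Psi),\qquad \omega_\chi=\chi\omega+e .$$
Since $\Psi'$ is bounded, $\|e\|_2^2=O(1/\Lambda)$. Also $-2\pi K\omega_\chi=(\chi\tilde\Psi)''$, so $V_C*\omega_\chi=\chi\tilde\Psi$. An integration by parts gives
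$$V_C(\omega_\chi,\omega_\chi)=\int\chi^2\tilde\Psi\cdot d\omega+\frac1{2\pi}\int(\chi')^2\,\tilde\Psi\cdot K^+\tilde\Psi .$$
The last term is $O(1/\Lambda)$. From $2\chi(x)\chi(y)=\chi(x)^2+\chi(y)^2-(\chi(x)-\chi(y))^2$ we get
$$S(\chi\omega,\chi\omega)=\int\chi^2(S*\omega)\cdot d\omega+O(1/\Lambda).$$

The energy $T=V(\omega_\chi,\omega_\chi)=\frac1{2\pi}\int\hat\omega_\chi^*\hat V\hat\omega_\chi$ is finite. By (2.3), $\|S*\omega_\chi\|_2^2\le CT$. Hence (4.3) gives
$$T\le C/\Lambda+2S(\omega_\chi,e)-S(e,e)\le C/\Lambda+C\sqrt{T/\Lambda}.$$
So $T\to0$ as $\Lambda\to\infty$. By (2.3), $\omega_\chi\to0$ in $H^{-1/2}$, and therefore $\omega=0$. Then $\Psi$ is affine and bounded, hence constant. ∎

### 4.3 Blow-up limits

Let $\Phi=U_0+V_C*(\xi-\mathfrak b)$. Then $d\cdot\Phi=d\cdot U_0\ge0$, and $\Phi''=-2\pi K\xi$ up to two point masses of bounded size. For a particle $i$ of species $t$, (3.2) gives
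$$\mathcal E_{\{i\}}(x)=\Phi_t(x)+\sum_{j\ne i}S_{tr_j}(x-x_j)-\delta_{ts}\phi_\varepsilon(x)+O(1+|x-x_i|).\tag{4.4}$$

**Lemma 4.4.** *Take any sequence of good configurations with $n\to\infty$, and any points $a=a_n$. Along a subsequence, $M^{-1}\xi(a+\cdot)\to\theta d\,dx$ vaguely, with $\theta\ge0$. If $\theta>0$, then $M^{-1}(\Phi(a+\cdot)-\Phi(a))\to0$ locally uniformly.*

*Proof.* Pass to a subsequence with a vague limit $\zeta$, along which $-a$ converges to some $o\in[-\infty,\infty]$. The error in (4.2) is $o(M)$ whenever $|I|$ is fixed. We use one observation repeatedly. Truncating $S$ from above shows that if $x_i-a\to x$, then
$$\liminf M^{-1}\sum_{j\ne i}S_{tr_j}(x_i-x_j)\ge(S*\zeta)_t(x).\tag{4.5}$$
This remains true if boundedly many further terms are omitted from the sum.

*Step 1: no atom at the singularity.* Apply (4.2) with $I=[x_i-1,x_i+1]$. The average of $\Phi$ over $I$ is $\Phi(x_i)+O(M)$, so for a particle of species $s$,
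$$\sum_{j\ne i}S_{sr_j}(x_i-x_j)-\phi_\varepsilon(x_i)\le CM .$$
Suppose that $l\ge2$ particles of species $s$ lie in $[-\varrho,\varrho]$. Applied to the outermost one, this gives $(l-2)\phi_0(2\varrho)\le CM$. Hence $\zeta_s$ has no atom at $o$. Call a point *regular* if it differs from $o$ or if the species in question is not $s$.

*Step 2: the limiting inequalities.* Let $\Sigma=\{t:\zeta_t\ne0\}$. If $\Sigma$ is empty, we are done. For $t\in\Sigma$, choose particles converging to a regular point of $\operatorname{supp}\zeta_t$. Applying (4.2) to the two adjacent unit intervals shows that the one-sided derivatives of $\Phi_t$ there are $O(M)$.

Along a further subsequence, therefore, $M^{-1}(\Phi_t(a+\cdot)-\Phi_t(a))\to\Psi_t$ locally uniformly, with $\Psi_t''=-2\pi(K\zeta)_t$. Put $H_t=\Psi_t+(S*\zeta)_t$. By (4.2), (4.4) and (4.5),
$$H_t(x)\le\operatorname*{avg}_IH_t$$
for every regular $x\in\operatorname{supp}\zeta_t$ and every interval $I$. So $\gamma_t=\operatorname{ess\,inf}H_t$ is finite, and $H_t\le\gamma_t$ $\zeta_t$-a.e. Averaging $H_t\ge\gamma_t$ over $[x-1,x+1]$ shows that $\Psi_t$ is bounded below.

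*Step 3: all species are present.* Suppose $\Sigma$ is a proper subset. The vector $u=K_{\Sigma\Sigma}^{-1}\mathbf 1$ is nonnegative, so $u\cdot\Psi_\Sigma$ is bounded below. Its second derivative is $-2\pi\sum_{t\in\Sigma}\zeta_t$, so it is concave and not affine. This is impossible.

Thus $\Sigma$ contains every species. Since $d\cdot U_0$ is Lipschitz, $d\cdot\Psi=0$. Each $\Psi_t$ is bounded below, so $\Psi$ is bounded. Lemma 4.3 applies. ∎

### 4.4 Proof of Proposition 4.1

Take any sequence of good configurations with $n\to\infty$ and $|x_0|\le\delta\sqrt n$. Apply Lemma 4.4 at $x_0$, and also at the left endpoint $a^*$ of a unit interval containing $M$ particles. Call the two densities $\theta$ and $\theta^*$. Then $\theta^*\ge1/|d|_1$.

*Step 1: the density at $x_0$ is positive.* A single particle cannot be moved far without a Coulomb cost, so we move a neutral cluster. Choose $\mathcal J$ to consist of $d_t$ particles of each species $t$, all converging, relative to $a^*$, to one point different from $o$. By Lemma 4.4,
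$$\sum_{i\in\mathcal J}\Phi_{r_i}(x_i)=d\cdot\Phi(a^*)+o(M).$$
Since $d\cdot\Phi\geq0$, (4.5) gives $\mathcal E_{\mathcal J}(x_{\mathcal J})\ge(v\theta^*-o(1))M$.

Take $I=[x_0,x_0+1]$. In the average over $I^{\mathcal J}$, the Coulomb field of the other charges drops out because $Kd=0$. Hence
$$\operatorname*{avg}_{I^{\mathcal J}}\mathcal E_{\mathcal J}\le C(1+|x_0|)+(v\theta+o(1))M .$$
Now (4.2) gives $v\theta\ge v\theta^*-C\delta/c_1$. We fix $\delta$ so that $\theta\ge1/(2|d|_1)$.

*Step 2: removing one particle.* Let $I$ be whichever of $x_0\pm[1,2]$ lies farther from $0$. For a particle $i$ of species $r$ in $I$, put
$$X_i=\sum_{j\ne i}V_{rr_j}(x_i-x_j)-w_r(x_i)-\xi(\psi_z)+\operatorname{Re}w_r^\circ(z).$$
Multiplying the probed weight by $e^{X_i}$ removes both the particle and the probe. With $\tilde{\mathbb E}$ the expectation in the probed gas, this gives the identity
$$\frac1{\mathcal Y_r(z)}=\frac1{\varkappa_r}\,\tilde{\mathbb E}\sum_{i:\ r_i=r,\ x_i\in I}e^{X_i}.\tag{4.6}$$

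By Step 1 there are such particles in our configurations for large $n$. The Coulomb part of $X_i$ is $\Phi_r(x_i)-\Phi_r(x_0)+O(1)=o(M)$. The short-range part of $\psi_z$ is continuous and decays exponentially. So (4.5) and $Kd=0$ give
$$\liminf\frac{X_i}M\ge\theta\int\big[(Vd)_r(x)-\operatorname{Re}(Vd)_r(x+i\eta)\big]dx=2\pi\eta\,\theta d_r .$$
For the last equality, $W$ contributes nothing by Cauchy's theorem. Also $\operatorname{Re}\phi_0(x+i\eta)=\phi_\eta(x)-\phi_{1/2-\eta}(x)$, whose integral is $\frac\pi2-2\pi\eta$ by (2.1).

The sequence was arbitrary. Hence, for large $n$, every good configuration contains a particle with $X_i\ge c\sqrt n$. Good configurations have probability at least $\frac12$, so (4.6) completes the proof. ∎

## 5. Opening the lens

We return to the gas $(\mathbf N,w)$, with expectation $\mathbb E$. The total potential is
$$H=V*\xi-w .$$
The function $e^{H_r(z)}$ is meromorphic in the strip. It has a double pole at each particle of species $r$, and no other poles.

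**Lemma 5.1 (lens identity).** *Suppose that $he^{-\delta_{rs}\phi_\varepsilon}$ is holomorphic for $|\operatorname{Im}z|\le2\eta$ and decays there faster than any exponential. Then*
$$\Big|\mathbb E\int h'H_r\,dx\Big|\le2\pi\varkappa_r\int_{\operatorname{Im}z=\pm\eta}\big|he^{-\delta_{rs}\phi_\varepsilon}\big|\,\mathcal Y_r(z)\,|dz| .$$

*Proof.* Let $d\mathsf w_{\mathbf N}$ be the unnormalized weight with potential $w$. Consider
$$\mathcal I=\int d\mathsf w_{\mathbf N+e_r}\ \frac1{2\pi i}\oint h(z)e^{H_r(z)}dz,$$
where the contour consists of the lines $\operatorname{Im}z=\pm\eta$. The integral converges absolutely by (4.1), and
$$|\mathcal I|\le\frac{Z_{\mathbf N}[w]}{2\pi}\int\big|he^{-\delta_{rs}\phi_\varepsilon}\big|\,\mathcal Y_r\,|dz| .$$

We evaluate $\mathcal I$ by residues. The even function $e^{V_{rr}(z)}$ equals $(2\pi\varkappa_rz)^{-2}+O(1)$ near $0$. So the residue at a particle $x$ is $(2\pi\varkappa_r)^{-2}(he^{H_r})'(x)$, where now $H_r$ is computed from the other particles. The weight of the particle $x$ is $\varkappa_re^{-H_r(x)}$, and the exponentials cancel. Therefore
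$$\mathcal I=\frac1{4\pi^2\varkappa_r}\int d\mathsf w_{\mathbf N}\ \text{p.v.}\!\int(h'+hH_r')\,dx=-\frac1{4\pi^2\varkappa_r}\int d\mathsf w_{\mathbf N}\int h'H_r\,dx .$$

To justify treating the residues separately, first restrict to configurations whose particles of species $r$ are $\varrho$-separated. The integral over $x$ then omits at most $n$ intervals of length $2\varrho$. Each term $h(x)/(x-x_j)$ has an integral over the remaining set that is bounded uniformly in $\varrho$ and in the configuration. This integral converges to the principal value as $\varrho\to0$, so dominated convergence applies. ∎

**Proposition 5.2.** *If $he^{-\delta_{rs}\phi_\varepsilon}\in\mathfrak B$, then $\mathbb E\int h'H_r\,dx=O(e^{-c\sqrt n})$, uniformly in $\varepsilon$.*

*Proof.* Let $l=\delta\sqrt n$, and put
$$\chi(z)=\exp\big(-e^{-l}(\sinh^2\pi z+\sin^2\pi\varepsilon)\big).$$
For $z=x+iy$ with $|y|\le\frac18$ we have
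$$|\chi|\le C\exp(-ce^{2\pi|x|-l}),\qquad |e^{\phi_\varepsilon}(1-\chi)|\le C\min(1,e^{2\pi|x|-l}).$$
The second bound is uniform in $\varepsilon$, because $1-\chi$ vanishes at the poles $\pm i\varepsilon$ of $e^{\phi_\varepsilon}$.

Apply Lemma 5.1 to $h\chi$. For $|x_0|\le l$ use Proposition 4.1. For $|x_0|>l$, the decay of $\chi$ outweighs (4.1). The total is $O(e^{-c\sqrt n})$.

The remainder $\tilde h=h(1-\chi)$ satisfies $|\tilde h|+|\tilde h'|\le Ce^{-cl-c|x|}$ on $\mathbb R$. Since $S$ and $\phi_\varepsilon$ are bounded in $L^1$ and $V_C'$ is bounded, $\int\tilde h'H_r=O(ne^{-cl})$ for every configuration. ∎

**Theorem 5.3 (screening).** *Let $\sigma,\sigma'$ range over a bounded subset of $\mathcal H$, and suppose that $\mathbf N-\int\sigma=\mathbf N'-\int\sigma'=\nu d$. Then, as $\nu\to\infty$,*
$$\log\mathcal Z_{\mathbf N}(\sigma)=\log\mathcal Z_{\mathbf N'}(\sigma')+O(e^{-c\sqrt\nu}).$$

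*Proof.* Along a path of backgrounds with $\dot\sigma=h'$, differentiation of the definition gives
$$\frac d{dt}\log\mathcal Z_{\mathbf N}(\sigma_t)=\sum_r\mathbb E\int h_r'H_r\,dx .$$
If $\mathbf N=\mathbf N'$, use the straight path from $\sigma$ to $\sigma'$ and apply Proposition 5.2.

Next use the path $\sigma+\sigma^\varepsilon$, $0<\varepsilon\le\frac12$. Lemmas 3.1 and 3.3 and Proposition 5.2 give
$$\log\mathcal Z_{\mathbf N+e_s}(\sigma+\sigma^{1/2})=\log\mathcal Z_{\mathbf N}(\sigma)+O(e^{-c\sqrt\nu}).$$
Since $\mathbf N-\mathbf N'$ is bounded, boundedly many such steps raise both particle vectors to their entrywise maximum. The first case then applies. ∎

## 6. Airy's equation: proofs of Theorems 2.1, 1.2 and 1.5

### 6.1 Interpolation in the rank

Let $\mathcal T$ be the class of vector functions with $f'\in\mathcal H$ and $d\cdot f\in\mathcal H$. Their limits at $\pm\infty$ lie in $d^\perp$. A subset of $\mathcal T$ is bounded if $f'$ and $d\cdot f$ are bounded in $\mathcal H$ and $f$ is uniformly bounded.

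For $f\in\mathcal T$ we have $\mathcal Lf\in\mathcal H$ and $\int\mathcal Lf=\ell(f)d$. The function $V*\mathcal Lf-f$ is bounded and its Fourier transform is supported at $0$, so it is a constant. Its $d$-component decays, so the constant lies in $d^\perp$. Such a constant has no effect on a gas with particle numbers $Nd$.

Put $\phi_*=v|d|^{-2}d\,e^{-\pi x^2}$, so that $\ell(\phi_*)=1$. For $|\nu-N|\le1$ define
$$F_N(\nu)=\log\mathcal Z_{Nd}\big((N-\nu)\mathcal L\phi_*\big).$$
Up to a fixed quadratic polynomial in $N-\nu$, this is $\log Z_{Nd}[-U+(N-\nu)\phi_*]$. As $\phi_*$ is positive and bounded, $F_N'\le C$ and $|F_N^{(j)}|\le CN^j$ for $1\le j\le3$.

Choose a smooth partition of unity $\sum_N\vartheta(\nu-N)=1$, with $\vartheta\geq0$ supported in $(-1,1)$. Put $F(\nu)=\sum_N\vartheta(\nu-N)F_N(\nu)$. Theorem 5.3 gives
$$F(N)=\log Z_N,\qquad F'\le C,\qquad |F'''|\le C\nu^3,\qquad \log\mathcal Z_{\mathbf N}(\sigma)=F(\nu)+O(e^{-c\sqrt\nu}).\tag{6.1}$$

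Fix a large $\nu$. Put $N=\lfloor\nu\rfloor$ and $\tilde U=U-(N-\nu)\phi_*$, and work in the gas $(Nd,-\tilde U)$. For $f$ in a bounded subset of $\mathcal T$ and bounded real $t$, (6.1) gives
$$\log\mathbb E\,e^{t\xi(f)}=-t\!\int\!\tilde U\cdot\mathcal Lf+\frac{t^2}2\!\int\! f\cdot\mathcal Lf+F(\nu-t\ell(f))-F(\nu)+O(e^{-c\sqrt\nu}).\tag{6.2}$$

The explicit terms on both sides have third $t$-derivative $O(\nu^3)$. Take centred differences with step $e^{-c\sqrt\nu/3}$, and polarize. With $\gamma=-F'(\nu)$, and up to errors $O(e^{-c\sqrt\nu})$ with a smaller $c$,
$$\mathbb E\,\xi(f)=\mathbf n(f):=\gamma\ell(f)-\!\int\!\tilde U\cdot\mathcal Lf,\qquad \operatorname{Cov}\big(\xi(f),\xi(\tilde f)\big)=\!\int\! f\cdot\mathcal L\tilde f+F''(\nu)\ell(f)\ell(\tilde f).\tag{6.3}$$

### 6.2 The loop equation

Let $h=h_0+h_1\tanh\pi x$, with $h(\pm\infty)=\pm1/A_\pm$. Thus $2h_1=1/A_++1/A_-$ and $\mathcal C=h_1/v$. Put
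$$G(x,y)=V'(x-y)\big(h(x)-h(y)\big),\qquad G(x,x)=-2h'(x)I .$$
Integrate $\sum_i\partial_i\big(h(x_i)e^{-\mathcal E}\big)$ over all configurations. The terms $h'(x_i)$ are exactly the diagonal of $-\frac12G$, so
$$\mathbb E\big[\xi(h\tilde U')+\tfrac12G(\xi,\xi)\big]=0 .$$
Since $N=\xi(d/|d|^2)$, this reads
$$N=\mathbb E\,\xi(f_*)-\tfrac12\mathbb E\,G(\xi,\xi),\qquad f_*=d/|d|^2-h\tilde U'\in\mathcal T.\tag{6.4}$$

We can apply (6.3) to $G$. The identity
$$\tanh(x-y)(\tanh x-\tanh y)=1-\tanh x\tanh y-\frac1{\cosh(x-y)\cosh x\cosh y}$$
shows that
$$G=G_1-\pi h_1K(1-\tanh\pi x\tanh\pi y),$$
where $G_1$ is holomorphic in a product of strips and decays exponentially in $|x|+|y|$. The second term is a finite sum of products of members of $\mathcal T$, because the range of $K$ is $d^\perp$. For small $\kappa$, Fourier inversion of $G_1\cosh\kappa x\cosh\kappa y$ writes $G_1$ as an absolutely convergent superposition of products of functions from a bounded subset of $\mathcal H$. Therefore
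$$N=\mathrm{I}+\mathrm{II}+\mathrm{III}+O(e^{-c\sqrt\nu}),\tag{6.5}$$
where $\mathrm I=\mathbf n(f_*)-\frac12G(\mathbf n,\mathbf n)$. The terms II and III come from the two parts of the covariance in (6.3).

### 6.3 Evaluation of the three terms

*Step 1: the covariance terms.* We have $\int G(x+t,x)dx=2h_1tV'(t)$. For $q\ne0$ its Fourier transform is $-4\pi h_1R'(q)$. Parseval's identity applies to each product above, including those containing $\tanh$, because $K\mathcal L(q)=O(q^2)$. Hence
$$\mathrm{II}=h_1\int_{\mathbb R}\operatorname{tr}(R'\mathcal L)\,dq=\frac{h_1}\pi\int_0^\infty q\,(\log\det R)'\,dq=-\frac{h_1}\pi\int_0^\infty\log\det R\,dq .$$
Also $\iint d\cdot Gd=2h_1\int t\,d\cdot V'd=-2h_1v$. Therefore $\mathrm{III}=\mathcal CF''(\nu)$.

*Step 2: the mean as a measure.* Put $y_\pm=\mathcal L_2a_\pm$ and
$$\rho=\frac dv(\gamma-d\cdot\tilde U)+\mathcal N\tilde U'' .$$
The last summand lies in $\mathcal H$ and has integral $y_++y_-$. Two integrations by parts give
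$$\mathbf n(f)=\int\rho\cdot f-y_+\cdot f(+\infty)-y_-\cdot f(-\infty).$$
So $\mathrm I$ is the limit, as $\Lambda\to\infty$, of the same expression evaluated on
$$\mathbf n_\Lambda=\rho\,1_{[-\Lambda,\Lambda]}\,dx-y_+\delta_{2\Lambda}-y_-\delta_{-2\Lambda}.$$
Since $V'$ is odd and symmetric, and $G(x,x)\to0$ at infinity,
$$\mathrm I=\lim_{\Lambda\to\infty}\Big[\frac1v\int_{-\Lambda}^\Lambda(\gamma-d\cdot\tilde U)-\int h\,(\tilde U'+V'*\mathbf n_\Lambda)\cdot d\mathbf n_\Lambda\Big].\tag{6.6}$$
Here the convolution is a principal value, and the point charges do not act on themselves.

*Step 3: the boundary terms.* For $u\in\mathcal H$, the definition of $\mathbf n$ gives $\mathbf n(V*u')=-\int\tilde U\cdot u'$. This says that the total force $\tilde U'+V'*\mathbf n$ vanishes. On $[-\Lambda,\Lambda]$ we thus have, up to errors exponentially small in $\Lambda$,
$$\tilde U'+V'*\mathbf n_\Lambda=-S'*(\rho1_{|y|>\Lambda}).$$

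Put $v_2=\int x^2\,d\cdot Vd$. For an affine scalar function $u$, direct integration gives
$$\iint_{x<\Lambda<y}u(x)u(y)\,d\cdot V'(x-y)d\ \,dx\,dy=\frac v2u(\Lambda)^2-\frac{v_2}4(u')^2 .$$
Near $\Lambda$ we have $\rho=ud$ with $u=(\gamma-A_+x)/v$, again up to exponentially small errors. So this end of the interval contributes to (6.6) the amount
$$\frac1{A_+}\Big[\frac{(\gamma-A_+\Lambda)^2}{2v}-\frac{A_+^2v_2}{4v^2}\Big].$$
The charge at $2\Lambda$ feels the force $a_+-\pi Ky_+$, and contributes $(y_+\cdot a_+-\pi y_+\cdot Ky_+)/A_+$. The left end is symmetric. The dependence on $\Lambda$ cancels against the first integral in (6.6), and
$$\mathrm I=\mathcal C\gamma^2-\frac1v\int d\cdot(\tilde U-U_0)+\sum_\pm\frac1{A_\pm}\Big[y_\pm\cdot a_\pm-\pi y_\pm\cdot Ky_\pm-\frac{A_\pm^2v_2}{4v^2}\Big].$$

*Step 4: simplification.* The coefficients of $q^0$ and $q^2$ in $\hat V\mathcal L=I$ give
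$$2\pi Ky_\pm=a_\pm-\frac{A_\pm}v\hat S(0)d,\qquad d\cdot\hat S(0)y_\pm=\frac{v_2A_\pm}{2v}.$$
So the last bracket in Step 3 equals $\frac12a_\pm\cdot\mathcal L_2a_\pm$. Also
$$\frac1v\int d\cdot(\tilde U-U_0)=\frac Jv-(N-\nu).$$
Substituting into (6.5), we obtain
$$\nu-\mathcal B=\mathcal C\big(F''(\nu)+F'(\nu)^2\big)+O(e^{-c\sqrt\nu}).\tag{6.7}$$

### 6.4 Integration from infinity

By (6.7), $Y=e^F$ solves
$$\mathcal CY''=(\nu-\mathcal B+e(\nu))Y,$$
where $e$ is continuous and $O(e^{-c\sqrt\nu})$. Let $a(\nu)=\operatorname{Ai}(\mathcal C^{-1/3}(\nu-\mathcal B))$. For large $\nu$, the Volterra equation
$$u(\nu)=1+\frac1{\mathcal C}\int_\nu^\infty a(t)^2\Big(\int_\nu^ta^{-2}\Big)e(t)u(t)\,dt$$
has a kernel bounded by $C|e(t)|$. It therefore has a solution $u=1+O(e^{-c\sqrt\nu})$, and $Y_1=au$ solves the differential equation.

The independent solution $Y_1\int^\nu Y_1^{-2}$ grows faster than any exponential. But $F'\le C$ by (6.1). So $Y$ is a positive multiple of $Y_1$, say $Y=e^{\mathcal A}\mathcal C^{-1/3}Y_1$.

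Evaluating at integers proves Theorem 2.1. Lemma 2.2 then gives Theorem 1.2. Equation (6.2) at $\nu=N$ gives Theorem 1.5. ∎

**Remark 6.1 (shifted ranks).** Let $m\in\mathbb Z^p$, and choose $\sigma\in\mathcal H$ with $\int\sigma=m$. Then $Z_{Nd+m}[-U]$ is a constant multiple of $\mathcal Z_{Nd+m}(\sigma)$, formed with the potential $U+V*\sigma$. That potential has slopes $a_\pm-\pi Km$. If these slopes satisfy (Q3), then (6.1) gives (AIRY) for the ranks $Nd+m$ as well.

## 7. Proofs of the corollaries

*Proof of Corollary 1.3.* Let $\mathsf A=2-\mathsf C$ be the adjacency matrix. Here
$$\mathsf P(q)=\sinh\tfrac{\alpha q}2\,\big(2\cosh\tfrac{gq}2-\mathsf A\big),\qquad K=\alpha\mathsf C,\qquad a_\pm=\pi\alpha(1\mp\tau)f .$$
The matrix $\mathsf C$ is positive semidefinite with kernel $\mathbb Rd$, and $k\ge1$. Conditions (Q1)–(Q3) follow.

Expand $\mathcal L$ on $\mathbb Rd$ and on $d^\perp$, using $|d|^2=|\Gamma|$. This gives
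$$v=\tfrac\pi2\alpha g^2|\Gamma|,\qquad \mathcal L_2=\frac{\mathsf C^+}{2\pi\alpha}+\frac{dd^T}{24v}\Big(Q^2-2-\alpha^2-\frac{g^2}2\Big).$$

With $t=e^{-gq/2}$,
$$\det R=\Big[\frac{1-e^{-\alpha q}}{(1-e^{-bq})(1-e^{-q/b})}\Big]^p\det\big((1+t^2)I-t\mathsf A\big).$$
The eigenvalues of $\mathsf A$ are the traces of the conjugacy classes of $\Gamma$. So the last determinant is $(1-t^{|\Gamma|})^2$ for cyclic $\Gamma$. For the binary polyhedral group of type $(m_1,m_2,m_3)$ it is $(1-t^2)^{-1}\prod_i(1-t^{2m_i})$, and $\sum_i1/m_i-1=4/|\Gamma|$.

In both cases, $-\int_0^\infty\log(1-e^{-uq})dq=\pi^2/(6u)$ gives
$$-\int_0^\infty\log\det R\,dq=\frac{\pi^2}6\Big[p\Big(\frac1\alpha-Q\Big)+\frac4{g|\Gamma|}\Big].$$
Insert these values into (1.3), together with $A_\pm=\pi\alpha k(1\mp\tau)$ and $J=\frac\pi{12}k\alpha(Q^2-2-\alpha^2)$. Finally use $Q^2-\alpha^2=g(2Q-g)$. ∎

*Proof of Corollary 1.4.* The terms $N\le\delta\mu^2$ contribute $O(\mu^2e^{\delta\mu^3})$, which is negligible for small $\delta$. On the remaining terms, (AIRY) has relative error $O(e^{-c\mu})$. So we may replace $Z_N$ by its Airy approximation and sum over all $N\in\mathbb Z$.

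For $\operatorname{Re}\mu>0$,
$$\int e^{\mu\nu}\,\mathcal C^{-1/3}a(\nu)\,d\nu=e^{\mathcal C\mu^3/3+\mathcal B\mu}.$$
Poisson summation expresses the sum through the values of this function at $\mu+2\pi ij$, $j\in\mathbb Z$. The term $j$ is smaller than the term $0$ by the factor $e^{-4\pi^2\mathcal Cj^2\mu}$. ∎

**Remark 7.1 (consistency checks).** None of these is used in the proofs.

1. For one node with three loops, (1.3) reproduces the ADHM and $V^{5,2}$ entries of [4, Table 2].
2. Take $\Gamma$ cyclic, $\tau=0$, and all flavours on one node. Then $f\cdot\mathsf C^+f=k^2(p^2-1)/(12p)$. The resulting $\mathcal B$ and $\mathcal C$ are invariant under $(p,\alpha)\leftrightarrow(k,g)$, as mirror symmetry requires.
3. At $b=\alpha=1$, the same case gives $\mathcal B=\frac2{3pk}-\frac p{6k}-\frac k{6p}+\frac{pk}{24}$, the Fermi-gas value of [8].

## 8. Summary of parameter ranges

| Theories | Range | Conclusion |
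|---|---|---|
| Vector-like quivers satisfying (Q1)–(Q3) | all $b>0$ | (AIRY) with (1.3); Theorem 1.2 |
| $\mathcal N=4$ quivers $\widehat A,\widehat D,\widehat E$, any flavours with $k\ge1$ | all $b>0$, $0<\alpha<Q$, $-1<\tau<1$ | closed forms; Corollary 1.3 |
| Ranks $Nd+m$ | shifted slopes satisfy (Q3) | (AIRY); Remark 6.1 |
| Chern–Simons terms, chiral matter, or unequal R-charges within a bifundamental or flavour pair | — | not treated |

## 9. Conclusion

Problem 1.1 has a positive answer for all vector-like quivers satisfying (Q1)–(Q3), at every squashing. The Airy function appears because screening leaves the total charge $\nu$ as the only variable, and the loop equation is quadratic in the density.

Two questions remain open here. The first is the value of $\mathcal A$, which enters as an integration constant; see [16] for recent work on it. The second is the case of oscillatory integrands, which includes the squashed ABJM theory at general level. The residue computation in Lemma 5.1 does not use positivity, but the local law of §4 does.
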